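\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Classifying positive critical points of Brascamp--Lieb inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
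\maketitle

\begin{abstract}
Consider the Euler--Lagrange system of Young's convolution inequality on $\R^d$.
We prove that every nonzero nonnegative solution in the natural Lebesgue spaces
is a triple of Gaussians, and is therefore a maximizer. No regularity, decay or
near-optimality is assumed. The proof has two steps. First, at a critical point
the functional decreases quadratically under all perturbations which oscillate,
concentrate or escape to infinity. Translations and dilations do not decrease it
in this way, and this forces the Fisher information to be finite. Second, the
equations imply equality in the Cram\'er--Rao and Fisher information inequalities.

The same argument shows that for every Brascamp--Lieb inequality with a finite
constant, with or without a Gaussian weight, every almost everywhere positive
critical point is a global maximizer. Positivity cannot be dropped in general,
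but it is automatic under a transversality condition. We also show that positive
Gaussian kernels, and the Strichartz inequalities in dimensions one and two, have
only Gaussian nonnegative critical points.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article concerns the Euler--Lagrange equations of the Brascamp--Lieb
inequalities. The maximizers of these inequalities are well understood. We ask
whether the equations have any other positive solutions, and we show that they do
not. Young's inequality is the case which needs the least notation, so we start there.

\subsection{Basic setup and main result}

Fix $d\ge1$ and $p_1,p_2,p_3\in(1,\infty)$ with $\sum_j1/p_j=2$, and write
$p_j'=p_j/(p_j-1)$. Young's inequality says that the ratio
\begin{equation}\label{eq:young}
 \frac{\iint F_1(x)F_2(y)F_3(-x-y)\,dx\,dy}{\|F_1\|_{p_1}\|F_2\|_{p_2}\|F_3\|_{p_3}}
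\end{equation}
is bounded over nonzero $F_j\in L^{p_j}(\R^d)$. Its nonnegative critical points
solve, for some $\lambda_j>0$, the system
\begin{equation}\label{eq:youngEL}
 F_j(x)^{p_j-1}=\lambda_j\,(F_k*F_l)(-x)\quad\text{a.e.},\qquad\{j,k,l\}=\{1,2,3\}.
\end{equation}

\begin{theorem}\label{thm:young}
Let $F_j\in L^{p_j}(\R^d)$ be nonzero nonnegative solutions of \eqref{eq:youngEL}.
Then there are $\alpha_j>0$, a positive definite matrix $A$, and points
$a_1+a_2+a_3=0$ such that
\[
 F_j(x)=\alpha_j\exp\big(-p_j'\ip{A(x-a_j)}{x-a_j}\big)\quad\text{a.e.}
\]
In particular $(F_1,F_2,F_3)$ maximizes \eqref{eq:young}.
\end{theorem}

\begin{remark}
The integrability assumption cannot be relaxed to weak $L^{p_j}$. Indeed,
$|x|^{-d/p_k}*|x|^{-d/p_l}$ is a positive multiple of $|x|^{-d/p_j'}$, so the
functions $F_j=|x|^{-d/p_j}$ solve \eqref{eq:youngEL}.
\end{remark}

Theorem \ref{thm:young} is a special case of the results in Section
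\ref{sec:general}. Before stating them, we describe what was known.

\subsection{Maximizers and critical points}

The supremum of \eqref{eq:young} was found by Beckner \cite{Be} and by Brascamp
and Lieb \cite{BL}, and the maximizers are Gaussian \cite{BL,L90}. Lieb \cite{L90}
showed that Gaussians determine the constant in every Brascamp--Lieb inequality.
The existence and the form of maximizers were settled by Barthe \cite{Ba}, Carlen,
Lieb and Loss \cite{CLL}, Bennett, Carbery, Christ and Tao \cite{BCCT}, and
Valdimarsson \cite{V}. A critical point which is assumed to be Gaussian is a
maximizer \cite[Proposition 3.6]{BCCT}. Near-maximizers were studied by Christ
\cite{Ch}, and in 2026 by Bennett and Christ \cite{BC}, Ammari \cite{Am}, and Ammari
and Figalli \cite{AF}. None of these results applies to a general solution of the
Euler--Lagrange equations, since its value could be far below the supremum.

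For conformally invariant inequalities the passage from maximizers to all positive
solutions is classical. Caffarelli, Gidas and Spruck \cite{CGS} made it for the
Sobolev inequality. For the Hardy--Littlewood--Sobolev inequality the problem was
raised by Lieb \cite{L83} and solved by Chen, Li and Ou \cite{CLO} and by Li
\cite{Li}; see also \cite{Lu} for recent work on uniqueness for that inequality.
The classification proofs use inversions in spheres, which are not symmetries of
\eqref{eq:youngEL}. For convolution with a fixed kernel, Kalachev and Sadov
\cite[Section 7]{KS} mention non-maximizing solutions among their open questions.
To our knowledge, the corresponding classification was not known for Young's
inequality, even when $d=1$, nor for general Brascamp--Lieb inequalities.

\subsection{Classification results for other inequalities}\label{sec:general}

A \emph{datum} consists of surjective linear maps $B_j:\R^n\to\R^{n_j}$ and
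exponents $c_j>0$, for $j\in[m]=\{1,\dots,m\}$, together with a quadratic form
$q(x)=\frac12\ip{Qx}{x}$, where $Q$ is positive semidefinite and may be zero. For
nonnegative integrable functions $\ff=(f_j)_{j\in[m]}$, put
\[
 \Lambda(\ff)=\int_{\R^n}e^{-q(x)}\prod_{j}f_j(B_jx)^{c_j}\,dx .
\]
The Brascamp--Lieb constant $\BL$ is the least constant such that
\begin{equation}\label{eq:BL}
 \Lambda(\ff)\le\BL\prod_j\Big(\int f_j\Big)^{c_j}\qquad\text{for all }\ff .
\end{equation}
We always assume that $\BL<\infty$.

\begin{definition}\label{def:critical}
Let $\ff$ be a tuple of probability densities with $\lambda=\Lambda(\ff)>0$, and
let $X$ be a random vector with density
\begin{equation}\label{eq:mu}
 \mu(x)=\lambda^{-1}e^{-q(x)}\prod_jf_j(B_jx)^{c_j}.
\end{equation}
We call $\ff$ a \emph{critical point} if $B_jX$ has density $f_j$ for every $j$.
It is \emph{positive} if every $f_j$ is positive almost everywhere, and it is a
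\emph{maximizer} if $\lambda=\BL$.
\end{definition}

Criticality says exactly that the ratio of the two sides of \eqref{eq:BL} is
stationary under the variations $f_j\mapsto(1+t\varphi)f_j$ with $\varphi$ bounded.
Our general result is the following.

\begin{theorem}\label{thm:general}
For every datum with $\BL<\infty$, every positive critical point is a maximizer.
If in addition $\sum_{j\in I}\ker B_j=\R^n$ for each $I\subseteq[m]$ with
$\sum_{j\in I}c_j=1$, then every $f_j$ is a Gaussian density.
\end{theorem}

In particular, there is no positive critical point when the constant is not
attained. Under a transversality condition, positivity follows from the equations.

\begin{theorem}\label{thm:nonneg}
Suppose that $\BL<\infty$, that $m\ge2$, that $p_j=1/c_j>1$ for all $j$, and that
$\ker B_j+\ker B_k=\R^n$ whenever $j\ne k$. Let $F_j\in L^{p_j}(\R^{n_j})$ be
nonzero and nonnegative, and suppose that for some $\lambda_j>0$,
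\begin{equation}\label{eq:EL}
 F_j(y)^{p_j-1}=\lambda_j\int_{\{B_jx=y\}}e^{-q(x)}\prod_{k\ne j}F_k(B_kx)\,d\sigma(x)
 \quad\text{for a.e. }y\text{ and all }j,
\end{equation}
where $\sigma$ is Lebesgue measure on the fiber. Then every $F_j$ is Gaussian, and
$(F_j^{p_j})_j$ gives equality in \eqref{eq:BL}.
\end{theorem}

\begin{remark}
Take $m=2$ and let $B_1,B_2$ be the coordinate projections of a product space.
Suppose that $TF(x)=\int e^{-q(x,y)}F(y)\,dy$ is bounded from $L^p$ to $L^r$, with
$1<p,r<\infty$. Applying Theorem \ref{thm:nonneg} to $(TF)^{r-1}$ and $F$, we see
that every nonzero nonnegative $F\in L^p$ solving
$F^{p-1}=\lambda T^*\big((TF)^{r-1}\big)$ is a Gaussian maximizer. For these kernels,
this extends Lieb's theorem \cite{L90} from maximizers to nonnegative critical points.
\end{remark}

\begin{remark}
Neither positivity in Theorem \ref{thm:general} nor transversality in Theorem
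\ref{thm:nonneg} can simply be removed. The Loomis--Whitney inequality bounds
$\int_{\R^3}F_1(y,z)F_2(x,z)F_3(x,y)$ by $\prod_j\|F_j\|_2$. If each $F_j$ is the
indicator of $[0,1]^2\cup[2,3]^2$, then \eqref{eq:EL} holds, but the ratio of the
two sides is $2^{-1/2}$.
\end{remark}

The second step of our method also applies to the Strichartz inequality for the
Schr\"odinger equation. Its maximizers in dimensions one and two are Gaussian
\cite{F,HZ}. It has other critical points, such as Hermite functions \cite{GHT,WZ},
and we show that none of the others is nonnegative.

\begin{theorem}\label{thm:strichartz}
Let $d\in\{1,2\}$, and let $f\in L^2(\R^d)$ be a nonzero nonnegative critical point
of $\|e^{it\Delta}f\|_{L^{2+4/d}(\R\times\R^d)}/\|f\|_2$. Then
$f(x)=\alpha e^{-\beta|x-a|^2}$ for some $\alpha,\beta>0$ and $a\in\R^d$.
\end{theorem}

\subsection{Rigidity via Fisher information}

The inequality for Fisher information which we use goes back to Stam \cite{St} and
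Carlen \cite{Ca}. It underlies the heat flow proofs of Brascamp--Lieb inequalities
\cite{CLL,BCCT}, and Carlen and Cordero-Erausquin \cite{CC} used its equality cases
to study maximizers. A heat flow for Strichartz norms was found in \cite{BBCH}. The
principle that a quantity which is monotone along a flow should be rigid at critical
points is familiar from the work of Dolbeault, Esteban and Loss \cite{DEL}.

The difficulty here is that a critical point is only known to be integrable, so
its Fisher information might be infinite. Most of our work goes into ruling this
out. We use difference quotients and a compactness argument, in the spirit of the
regularity theorem of Christ and Xue \cite{CX} for a different inequality. We
expand the functional in the Hellinger metric, which Ammari \cite{Am} uses near
maximizers. We also borrow the subsequence splitting of Kadec and Pe{\l}czy\'nski
\cite{KP}, the frequency localization behind Tartar's $H$-measures \cite{Ta}, and
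the refined arithmetic--geometric mean inequality of Aldaz \cite{Al}. The forms of
these three tools that we need are proved below. The factors removed in Section
\ref{sec:split} correspond to the independent subspaces of Valdimarsson \cite{V}.

\section{Outline of the proof}

Here we reduce Theorem \ref{thm:general} to four propositions, which are proved in
Sections \ref{sec:split}, \ref{sec:reg} and \ref{sec:rigid}. The other three
theorems are proved in Section \ref{sec:examples}.

\subsubsection*{Notational conventions}

Until the end of Section \ref{sec:rigid} we fix a datum and a positive critical
point $\ff$, with Borel representatives taking values in $(0,\infty)$. We use
$\lambda,\mu,X$ from Definition \ref{def:critical} and set $X_j=B_jX$. If $w_j$ is
a function on $\R^{n_j}$, then inside $\E$ or $\P$ the symbol $w_j$ means $w_j(X_j)$.
Indices with $n_j=0$ contribute nothing and are discarded. For $I\subseteq[m]$ let
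\[
 c(I)=\sum_{j\in I}c_j,\qquad N_I=\sum_{j\in I}\ker B_j,\qquad
 E_I=\ker Q\cap\bigcap_{k\notin I}\ker B_k .
\]
We also put $c_*=\min_jc_j$ and $\theta=\max\{c(I):c(I)<1\}<1$. Invertible linear
changes of variables in $\R^n$ and in the spaces $\R^{n_j}$ multiply $\Lambda$ by a
constant and preserve all the notions we use. The value of $C$ may change from line
to line.

\subsection{The basic inequality}

We use the finiteness of $\BL$ through the following lemma.

\begin{lemma}\label{lem:basic}
There is $K<\infty$ such that for all Borel functions $w_j\ge0$,
\begin{equation}\label{eq:basic}
 \E\Big[e^{q(X)/2}\prod_jw_j^{c_j}\Big]\le K\prod_j(\E w_j)^{c_j}.
\end{equation}
Moreover, $N_I\ne\R^n$ implies $c(I)\le1$. In particular $c_j\le1$ for all $j$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
The left side equals
$\lambda^{-1}\int e^{-q(x/\sqrt2)}\prod_j(w_jf_j)(B_jx)^{c_j}dx$. Substitute
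$x=\sqrt2z$, apply \eqref{eq:BL}, and note that $\int w_jf_j=\E w_j$ by criticality.

Now let $I$ be nonempty and let $\xi\neq0$ be orthogonal to $N_I$. The variable
$\ip{\xi}{X}$ has no atoms, and it is a function of $X_j$ for each $j\in I$. Let all
$w_j$ with $j\in I$ be the indicator of one event of probability $p$ determined by
this variable, and let the other $w_j$ be $1$. Then $p\le Kp^{c(I)}$ for all
$p\in(0,1)$, so $c(I)\le1$.
\end{proof}

\subsection{Removing copies of H\"older's inequality}

A datum may contain a copy of H\"older's inequality, whose maximizers are arbitrary
functions. No regularity can be expected until such copies are removed.

\begin{definition}
A set $I\subseteq[m]$ is a \emph{H\"older set} if $c(I)=1$ and either $E_I\ne0$ or
$N_I\ne\R^n$. The datum is \emph{reduced} if it has no H\"older set.
\end{definition}

By Lemma \ref{lem:basic}, a reduced datum satisfies
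\begin{equation}\label{eq:reduced}
 c(I)\ge1\quad\Longrightarrow\quad N_I=\R^n .
\end{equation}

\begin{proposition}\label{prop:split}
If $I$ is a H\"older set, then $E_I\neq0$ and $\R^n=E_I\oplus N_I$. The two
components of $X$ in this decomposition are independent.
\end{proposition}

\subsection{How regularity arises}

Let $\bg$ be a tuple of probability densities, and write $g_j=(1+r_j)^2f_j$ with
$r_j\ge-1$. Its Hellinger distance from $\ff$ is
\[
 h(\bg)=\Big(\sum_j\|\sqrt{g_j}-\sqrt{f_j}\|_2^2\Big)^{1/2}
 =\Big(\sum_j\E r_j^2\Big)^{1/2}.
\]
To second order, $1-\Lambda(\bg)/\lambda$ is
$2\sum_jc_j\E r_j^2-2\E(\sum_jc_jr_j)^2$. We have no information on the sign of this
form in general. However, if the perturbation tends weakly to zero, then only a
family of the $r_j$ of total weight at most $\theta$ can reinforce one another. This
leads to the following estimate.

\begin{proposition}\label{prop:coercive}
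Suppose that the datum is reduced. There is $\kappa>0$ with the following property.
Let $\bg^\ell$ be tuples of probability densities with $0<h_\ell=h(\bg^\ell)\to0$, and
suppose that $\big((g_j^\ell)^{1/2}-f_j^{1/2}\big)/h_\ell\rightharpoonup0$ weakly in
$L^2(\R^{n_j})$ for each $j$. Then
\[
 \liminf_{\ell\to\infty}\,h_\ell^{-2}\big(1-\Lambda(\bg^\ell)/\lambda\big)\ge\kappa .
\]
\end{proposition}

If $\ff$ were rough, its small translates would be such a sequence. But they
barely change $\Lambda$, and the same is true of dilations. This gives regularity.

\begin{proposition}\label{prop:regular}
If the datum is reduced, then $\sqrt{f_j}\in H^1(\R^{n_j})$ and
$\ip{y}{\nabla\sqrt{f_j}(y)}\in L^2(\R^{n_j})$ for every $j$.
\end{proposition}

\subsection{Rigidity and induction on the dimension}

With this regularity we may differentiate the equations. Doing so gives two
expressions for the dimension $n$, and their difference is a sum of nonnegative terms.

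\begin{proposition}\label{prop:rigid}
If the datum is reduced, then $\mu$ and all $f_j$ are Gaussian, and $\lambda=\BL$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Under the additional hypothesis of the theorem, Proposition \ref{prop:split} excludes
H\"older sets, so the second assertion follows from Proposition \ref{prop:rigid}.
We prove the first assertion by induction on $n$. It is trivial if $n=0$ or $m=0$,
and by Proposition \ref{prop:rigid} we may assume that there is a H\"older set $I$.

Write $x=(e,z)\in E_I\oplus N_I$. For $j\in I$ we have $\ker B_j\subseteq N_I$, so
$B_j$ is injective on $E_I$ and $\R^{n_j}=B_jE_I\oplus B_jN_I$. After linear changes
of variables, therefore,
\[
 B_j(e,z)=(e,B_j'z)\quad(j\in I),\qquad B_k(e,z)=B_k'z\quad(k\notin I),\qquad
 q(e,z)=q'(z),
\]
with surjective maps $B_j'$. This defines a datum on $N_I$, with functional $\Lambda'$
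and constant $\BL'$. Let $\rho$ be the density of the $E_I$-component of $X$, let $Z$
be the $N_I$-component, and let $f_j'$ be the density of $B_j'Z$, which is positive.
By independence and criticality, $f_j=\rho\otimes f_j'$ for $j\in I$ and $f_k=f_k'$
for $k\notin I$. Since $c(I)=1$, formula \eqref{eq:mu} shows that $Z$ has density
$\lambda^{-1}e^{-q'}\prod_j(f_j'\circ B_j')^{c_j}$. Hence $\ff'$ is a positive critical
point with $\Lambda'(\ff')=\lambda$.

Testing \eqref{eq:BL} on functions of the form $\rho\otimes g_j'$ for $j\in I$ gives
$\BL'\le\BL<\infty$. So $\lambda=\BL'$ by induction. Conversely, apply the inequality
on $N_I$ for each fixed $e$, and then H\"older's inequality in $e$ with the weights
$(c_j)_{j\in I}$. This gives $\BL\le\BL'$, and so $\lambda=\BL$.
\end{proof}

\section{Splitting along a H\"older set}\label{sec:split}

In this section $I$ is a H\"older set, and we abbreviate $E=E_I$ and $N=N_I$.

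\begin{lemma}\label{lem:span}
We have $E+N=\R^n$, and consequently $E\ne0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:span}]
If $N=\R^n$ then $E\ne0$ by definition. Otherwise let $\pi:\R^n\to\R^n/N$ be the
quotient map and let $A$ be an open ball in the quotient. Since $\mu$ is positive,
$p=\P[\pi X\in A]>0$. This event is determined by $X_j$ for each $j\in I$, and
$c(I)=1$. So \eqref{eq:basic} gives, for $k\notin I$,
\[
 \P[\pi X\in A,\ |X_k|>R]\le Kp\,\P[|X_k|>R]^{c_k},\qquad
 \P[\pi X\in A,\ q(X)>R]\le Kp\,e^{-R/2}.
\]
Let $\Omega=\{x:q(x)\le R\text{ and }|B_kx|\le R\text{ for all }k\notin I\}$. If $R$
is large, independently of $A$, then $\P[\pi X\in A,\ X\in\Omega]\ge p/2$. Thus
$\pi\Omega$ is dense. Since $\Omega$ lies within a bounded distance of $E$, it follows
that $\pi E=\R^n/N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Fix $v\in E$ and set $U(x)=\mu(x-v)/\mu(x)$ and $u_j(y)=f_j(y-B_jv)/f_j(y)$. Since
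$Qv=0$ and $B_kv=0$ for $k\notin I$,
\[
 U(x)=\prod_{j\in I}u_j(B_jx)^{c_j}\le\sum_{j\in I}c_ju_j(B_jx).
\]
Both sides have expectation $1$, the right side by criticality. Equality in the
arithmetic--geometric mean inequality gives $U=u_j\circ B_j$ a.e.\ for every $j\in I$.
Hence $U$ is a.e.\ invariant under translation by any element of $\ker B_j$, $j\in I$,
and therefore by any element of $N$. That is, for $v\in E$ and $z\in N$,
\begin{equation}\label{eq:cross}
 \mu(x-v+z)\,\mu(x)=\mu(x-v)\,\mu(x+z)\qquad\text{for a.e. }x.
\end{equation}
If $v\in E\cap N$, we take $z=v$ and get $\int\sqrt{\mu(x-v)\mu(x+v)}\,dx=1$. Equality
in the Cauchy--Schwarz inequality makes $\mu$ periodic under $2v$, so $v=0$. By Lemma
\ref{lem:span}, $\R^n=E\oplus N$. Finally, by Fubini's theorem there is one $x$ for
which \eqref{eq:cross} holds for a.e.\ $(v,z)\in E\times N$. This writes $\mu$ as the
product of a function on $E$ and a function on $N$.
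\end{proof}

\section{Regularity of critical points}\label{sec:reg}

Throughout this section the datum is reduced. We treat concentrating perturbations
in Section \ref{sec:conc} and oscillating ones in Section \ref{sec:osc}. Section
\ref{sec:point} gives a substitute for Taylor's formula when the perturbation is not
pointwise small. Propositions \ref{prop:coercive} and \ref{prop:regular} then follow.
We usually suppress the sequence index $\ell$, and we use twice the elementary bound
\begin{equation}\label{eq:minmax}
 \prod_{j\in I}a_j^{c_j}\le\big(\min_{I}a_j\big)^{c_*}\big(\max_{I}a_j\big)^{1-c_*}
 \qquad\text{if }c(I)=1\text{ and }a_j\ge0.
\end{equation}

\subsection{Concentrating perturbations}\label{sec:conc}

The first lemma says that a family of total weight at least one cannot concentrate on
a common event.

\begin{lemma}\label{lem:conc}
Let $c(I)\ge1$. For $j\in I$ let $w_j=w_j^\ell\ge0$ satisfy $\E w_j\le1$, and suppose
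that $\delta=\max_{j\in I}\P[w_j>0]\to0$. Then $\E\min_{j\in I}w_j\to0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
If $c(I)>1$, then \eqref{eq:basic} gives
$\P[\min_Iw_j>t]\le K\delta^{c(I)-1}\sum_I\P[w_j>t]$ for $t>0$, and we integrate in $t$.

Suppose that $c(I)=1$. Then $E_I=0$ and $N_I=\R^n$, and $n\ge2$ because the $B_j$ are
nonzero. It suffices to show that $\E\prod_Iw_j^{c_j}\to0$. Let
\[
 \Omega=\{x:q(x)\le R,\text{ and }|B_kx|\le R,\ f_k(B_kx)\le R\text{ for all }k\notin I\}.
\]
By \eqref{eq:basic},
\[
 \E\Big[\one_{X\notin\Omega}\prod_Iw_j^{c_j}\Big]
 \le Ke^{-R/2}+K\sum_{k\notin I}\P\big[|X_k|>R\text{ or }f_k(X_k)>R\big]^{c_k},
\]
which is small for large $R$, uniformly in $\ell$. So we fix $R$ and work on $\Omega$.
Since $E_I=0$, this set lies in a closed ball $D$. Put $g_j=w_jf_j\one_{B_jD}$, so that
$\int g_j\le1$. As $f_j$ is positive and $B_jD$ is bounded, the Lebesgue measures
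satisfy $\eta=\max_I|\{g_j>0\}|\to0$. On $\Omega$ we have
$\mu\le C\prod_I(f_j\circ B_j)^{c_j}$. By \eqref{eq:minmax}, H\"older's inequality, and
the bound $\int_Dg_j\circ B_j\le C$,
\begin{equation}\label{eq:local}
 \E\Big[\one_{X\in\Omega}\prod_Iw_j^{c_j}\Big]\le C\int_D\prod_Ig_j(B_jx)^{c_j}dx
 \le C\Big(\int_D\min_Ig_j(B_jx)\,dx\Big)^{c_*}.
\end{equation}

Since $N_I=\R^n$, there is a basis $e_1,\dots,e_n$ with $e_i\in\ker B_{j(i)}$ and
$j(i)\in I$. Let $H_i$ be the span of the basis vectors other than $e_i$, and let
$D_t=\{x\in D:\min_Ig_j(B_jx)>t\}$. The projection of $D_t$ to $H_i$ along $e_i$ lies in
$\{x\in H_i:|x|\le C,\ g_{j(i)}(B_{j(i)}x)>t\}$. This set has $(n-1)$-dimensional measure
at most $C|\{g_{j(i)}>t\}|$, because $B_{j(i)}$ is surjective on $H_i$. The
Loomis--Whitney inequality \cite{LW} bounds $|D_t|^{n-1}$ by a constant times the
product of these $n$ measures. Hence
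\[
 |D_t|\le C\max_I|\{g_j>t\}|^{n/(n-1)}\le C\eta^{1/(n-1)}\sum_I|\{g_j>t\}|.
\]
Integrating over $t>0$ shows that \eqref{eq:local} tends to zero.
\end{proof}

\subsection{Oscillating perturbations}\label{sec:osc}

\begin{lemma}\label{lem:osc}
For each $j$, let $a_j=a_j^\ell\rightharpoonup0$ weakly in $L^2(f_j\,dy)$, with $a_j^2$
uniformly integrable with respect to $f_j\,dy$. Then
\[
 \limsup_{\ell\to\infty}\Big(\E\Big(\sum_jc_ja_j\Big)^2-\theta\sum_jc_j\E a_j^2\Big)\le0.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:osc}]
Pass to a subsequence along which the upper limit is a limit. Given $\eps\in(0,1)$,
choose $M$ with $\E[a_j^2\one_{|a_j|>M}]\le\eps^2$ for all $j$ and $\ell$. Along a
further subsequence, $a_j\one_{|a_j|\le M}$ has a weak limit $\bar a_j$, with
$|\bar a_j|\le M$ and $\E\bar a_j^2\le\eps^2$. Replacing $a_j$ by
$a_j\one_{|a_j|\le M}-\bar a_j$ changes our expression by $O(\eps)$. We may thus assume
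that the $a_j$ are uniformly bounded. Since $f_j>0$, bounded functions times $f_j$ are
dense in $L^1(\R^{n_j})$. So $\int a_j\psi\to0$ for every $\psi\in L^1(\R^{n_j})$.

For $\chi\in L^2(\R^n)$ put $\Psi_j=\chi\cdot(a_j\circ B_j)$. We claim that
\begin{equation}\label{eq:osc}
 \limsup\Big(\Big\|\sum_jc_j\Psi_j\Big\|_2^2-\theta\sum_jc_j\|\Psi_j\|_2^2\Big)\le0 ;
\end{equation}
the lemma is the case $\chi=\sqrt\mu$. By density and the uniform bound on $a_j$, we may
assume that $\hat\chi$ is smooth and supported in a ball of radius $R$ about the origin.
The transforms $\hat\Psi_j$ are uniformly bounded and tend to zero pointwise, so bounded
frequencies contribute $o(1)$ to \eqref{eq:osc}.

The Fourier transform of $a_j\circ B_j$ is supported on $V_j=(\ker B_j)^\perp$. Hence
$\hat\Psi_j(\xi)=0$ unless $j$ belongs to
$I(\xi)=\{j:\operatorname{dist}(\xi,V_j)\le R\}$. If $N_I=\R^n$, then
$\bigcap_IV_j=0$, so the set of $\xi$ with $I(\xi)=I$ is bounded. By \eqref{eq:reduced},
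it follows that $c(I(\xi))\le\theta$ for all large $\xi$. For such $\xi$, the
Cauchy--Schwarz inequality gives
$|\sum_jc_j\hat\Psi_j(\xi)|^2\le\theta\sum_jc_j|\hat\Psi_j(\xi)|^2$. Plancherel's theorem
now proves \eqref{eq:osc}.
\end{proof}

\subsection{A pointwise inequality}\label{sec:point}

For $r\in[-1,\infty)^m$ and $T\subseteq[m]$, define
\[
 U_T=\prod_{j\in T}(1+r_j)^{2c_j},\qquad \D_T=1+\sum_{j\in T}c_j(r_j^2+2r_j)-U_T,
 \qquad\D(r)=\D_{[m]}.
\]
Near the origin, Taylor's formula reads
\begin{equation}\label{eq:taylor}
 \D(r)=2\sum_jc_jr_j^2-2\Big(\sum_jc_jr_j\Big)^2+O(|r|^3).
\end{equation}

\begin{lemma}\label{lem:point}
There are $\kappa_0,C>0$, depending only on the exponents, such that for all
$r\in[-1,\infty)^m$,
\[
 \D(r)\ge\kappa_0\max_jr_j^2-C\sum_{I:\,c(I)\ge1}\min_{j\in I}r_j^2
 -C\sum_{I:\,c(I)>1}\prod_{j\in I}|r_j|^{2c_j}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:point}]
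Let $\varrho=\max_j|r_j|$ and $t=\max_{c(I)\ge1}\min_{j\in I}|r_j|$, with $t=0$ if there
is no such $I$. Errors of size $Ct^2$ are permitted. The set $T=\{j:|r_j|>t\}$ has
$c(T)\le\theta$, by the definition of $t$.

Suppose first that $t\le t_0$, where $t_0\le\frac12$ will be chosen below. The
arithmetic--geometric mean inequality gives $U_T\le(1+\sum_Tc_jr_j)^2$. Therefore
\[
 \D_T\ge\sum_Tc_jr_j^2-\Big(\sum_Tc_jr_j\Big)^2\ge(1-\theta)\sum_Tc_jr_j^2
 \ge(1-\theta)c_*(\varrho^2-t^2).
\]
Taylor's formula gives $|\D_{T^c}|\le Ct^2$ and $|U_{T^c}-1|\le Ct$. Also
$|U_T-1|\le C(\varrho+\varrho^2)$, by Taylor's formula if $\varrho\le\frac12$ and by
$0\le U_T\le(1+\varrho)^2$ otherwise. From the identity
$\D=\D_T+\D_{T^c}-(U_T-1)(U_{T^c}-1)$ we get
\[
 \D\ge(1-\theta)c_*\varrho^2-Ct^2-Ct\varrho-Ct_0\varrho^2 ,
\]
with $C$ independent of $t_0$. Choose $t_0$ small, and use
$t\varrho\le\eps\varrho^2+t^2/\eps$ with $\eps$ small. This proves the lemma in this case.

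Now suppose that $t>t_0$, so that additive constants are permitted errors. With
$L=\{j:r_j>1\}$ we have
\[
 \D\ge c_*\varrho^2-C-C\prod_{j\in L}|r_j|^{2c_j}.
\]
If $c(L)>1$, the product is one of the error terms. If $c(L)<1$, it is at most
$(1+\varrho)^{2\theta}\le\eps\varrho^2+C_\eps$. If $c(L)=1$, then $\min_L|r_j|\le t$, and
by \eqref{eq:minmax} the product is at most
$t^{2c_*}\varrho^{2-2c_*}\le\eps\varrho^2+C_\eps t^2$. Taking $\eps$ small completes the
proof.
\end{proof}

\subsection{Combining the estimates}

\begin{proof}[Proof of Proposition \ref{prop:coercive}]
We pass to a subsequence realizing the lower limit. Write $h=h_\ell$,
$r_j=\sqrt{g_j/f_j}-1$ and $\phi_j=r_j/h$. Then $\sum_j\E\phi_j^2=1$, and
$\phi_j\rightharpoonup0$ in $L^2(f_j\,dy)$. By criticality,
$\E[r_j^2+2r_j]=\int(g_j-f_j)=0$. Hence
\begin{equation}\label{eq:deficit}
 1-\Lambda(\bg)/\lambda=\E\,\D(r).
\end{equation}

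Along a further subsequence, the limit
$\tau_j(M)=\lim_\ell\E[\phi_j^2\one_{|\phi_j|\le M}]$ exists for every integer $M$, and it
increases to some $\tau_j\le1$ as $M\to\infty$. Choose $M_\ell\to\infty$ so slowly that
$M_\ell h\to0$ and $\E[\phi_j^2\one_{|\phi_j|\le M_\ell}]\le\tau_j+o(1)$ for every $j$. Set
\[
 a_j=\phi_j\one_{|\phi_j|\le M_\ell},\qquad b_j=\phi_j-a_j .
\]
Then $\limsup_\ell\E[a_j^2\one_{|a_j|>M}]\le\tau_j-\tau_j(M)$, so $a_j^2$ is uniformly
integrable. Also $\P[b_j\ne0]\le M_\ell^{-2}\to0$. Thus $b_j\rightharpoonup0$, and hence
$a_j\rightharpoonup0$. Let $\mathcal B$ be the event that some $b_j$ is nonzero. We have
$\P[\mathcal B]\to0$, and so $\E[a_j^2\one_{\mathcal B}]\to0$.

Outside $\mathcal B$ we have $r_j=ha_j$ and $|r_j|\le M_\ell h\to0$. By \eqref{eq:taylor}
and Lemma \ref{lem:osc},
\[
 h^{-2}\E[\D\one_{\mathcal B^c}]=2\sum_jc_j\E a_j^2-2\E\Big(\sum_jc_ja_j\Big)^2+o(1)
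 \ge2(1-\theta)c_*\sum_j\E a_j^2-o(1).
\]
On $\mathcal B$ we apply Lemma \ref{lem:point}. If $c(I)\ge1$, then by Lemma
\ref{lem:conc},
\[
 \E\Big[\one_{\mathcal B}\min_I\phi_j^2\Big]
 \le\E\min_Ib_j^2+\sum_j\E[a_j^2\one_{\mathcal B}]\to0 .
\]
If $c(I)>1$, then \eqref{eq:basic} gives
$h^{-2}\E\prod_I|r_j|^{2c_j}\le Kh^{2c(I)-2}\to0$. Therefore
\[
 h^{-2}\E[\D\one_{\mathcal B}]\ge\frac{\kappa_0}m\sum_j\E b_j^2-o(1).
\]
Add the two estimates and use \eqref{eq:deficit}. Since
$\sum_j(\E a_j^2+\E b_j^2)=1$, the proposition holds with
$\kappa=\min\{2(1-\theta)c_*,\kappa_0/m\}$.
\end{proof}

\subsection{Translations and dilations}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Let $\mathcal U_j^t$ be the unitary group on $L^2(\R^{n_j})$ given either by
$\psi\mapsto\psi(\cdot-tB_jv)$ for all $j$, with $v\in\R^n$ fixed, or by
$\psi\mapsto e^{-tn_j/2}\psi(e^{-t}\cdot)$ for all $j$. Put
$g_j^t=(\mathcal U_j^t\sqrt{f_j})^2$. By a change of variables, in the two cases
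$\Lambda(\bg^t)/\lambda$ equals
\[
 \E\,e^{-t\ip{QX}{v}-t^2q(v)}\qquad\text{and}\qquad
 e^{t(n-\sum_jc_jn_j)}\,\E\,e^{-(e^{2t}-1)q(X)} .
\]
By \eqref{eq:basic}, $q(X)$ and $|QX|$ have all moments. In either case Jensen's
inequality gives $\Lambda(\bg^t)\Lambda(\bg^{-t})\ge\lambda^2e^{-Ct^2}$ for $|t|\le1$. So at
least one of the two signs of $t$ satisfies
\begin{equation}\label{eq:flat}
 \Lambda(\bg^t)\ge\lambda(1-Ct^2).
\end{equation}

The function $h(t)=h(\bg^t)$ is even and tends to zero with $t$. We claim that
$h(t)=O(|t|)$. If not, there are $t_\ell\to0$ with $h(t_\ell)/|t_\ell|\to\infty$, and we may
choose their signs so that \eqref{eq:flat} holds. For $\psi\in C_c^\infty$,
\[
 \ip{\mathcal U_j^t\sqrt{f_j}-\sqrt{f_j}}{\psi}
 =\ip{\sqrt{f_j}}{\mathcal U_j^{-t}\psi-\psi}=O(|t|).
\]
The normalized differences are bounded in $L^2$, so they tend weakly to zero.
Proposition \ref{prop:coercive} and \eqref{eq:flat} now give
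$\kappa\le\liminf Ct_\ell^2/h(t_\ell)^2=0$, a contradiction.

Thus the difference quotients $(\mathcal U_j^t\sqrt{f_j}-\sqrt{f_j})/t$ are bounded in
$L^2$, and their distributional limits belong to $L^2$. For translations this gives
$\sqrt{f_j}\in H^1$, since $B_j$ is surjective. For dilations it gives the second assertion.
\end{proof}

\section{Rigidity}\label{sec:rigid}

We now prove Proposition \ref{prop:rigid}, so the datum is reduced, and we may assume
$m\ge1$. Define the scores
\[
 s_j=\frac{\nabla f_j}{f_j},\qquad S(x)=-Qx+\sum_jc_jB_j^*s_j(B_jx).
\]
By Proposition \ref{prop:regular}, $f_j\in W^{1,1}$, and both $s_j(X_j)$ and
$\ip{X_j}{s_j(X_j)}$ are square integrable. So $S=S(X)$ is square integrable too. Let
$J=\E[SS^*]$ and $J_j=\E[s_js_j^*]$ be the Fisher information matrices.

\subsection{Identities for the score}

\begin{lemma}\label{lem:score}
We have $\mu\in W^{1,1}(\R^n)$ and $\nabla\mu=\mu S$. Moreover,
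\begin{gather}
 \E[S\mid X_j]=B_j^*s_j(X_j),\qquad\E[S(QX)^*]=-Q,\label{eq:cond}\\
 J=Q+\sum_jc_jB_j^*J_jB_j,\label{eq:fisher}\\
 n=\E\ip{QX}{X}+\sum_jc_jn_j.\label{eq:poho}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:score}]
In \eqref{eq:mu}, replace $f_j^{c_j}$ by $(\min\{f_j,1/\eps\}^{c_j}-\eps^{c_j})_+$ and call
the result $\mu_\eps$. Each new factor is a bounded Lipschitz function of $f_j$, so the
chain and product rules apply in $W^{1,1}_{\mathrm{loc}}\cap L^\infty$. They give
\[
 0\le\mu_\eps\le\mu,\qquad
 |\nabla\mu_\eps|\le\mu\Big(|Qx|+\sum_jc_j|B_j^*s_j(B_jx)|\Big),
\]
and $\mu_\eps\to\mu$ and $\nabla\mu_\eps\to\mu S$ almost everywhere. Both majorants are
integrable, which proves the first assertion.

For $\psi\in C_c^\infty(\R^{n_j})$, two integrations by parts and criticality give
\[
 \E[S\psi(X_j)]=-B_j^*\,\E[\nabla\psi(X_j)]=-B_j^*\int f_j\nabla\psi
 =\E[B_j^*s_j(X_j)\psi(X_j)].
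\]
This is the first identity in \eqref{eq:cond}. Next, $S(QX)^*$ and
$\ip{X}{S}=-\ip{QX}{X}+\sum_jc_j\ip{X_j}{s_j}$ are integrable. Integrate by parts against
a cutoff $\chi(x/R)$ and let $R\to\infty$. This gives $\E[S(QX)^*]=-Q$ and
$\E\ip{X}{S}=-n$. In the same way $\E\ip{X_j}{s_j}=-n_j$, and \eqref{eq:poho} follows.
Finally, expand the second factor of $\E[SS^*]$ and use \eqref{eq:cond} to obtain
\eqref{eq:fisher}.
\end{proof}

\subsection{Equality in the information inequalities}

A probability density cannot be constant in any direction, so $J$ and the $J_j$ are
positive definite. After linear changes of variables, we assume from now on that all of
them are identity matrices. Then \eqref{eq:fisher} becomes
\begin{equation}\label{eq:frame}
 \Id=Q+\sum_jc_jB_j^*B_j .
\end{equation}

\begin{lemma}\label{lem:equality}
For every $j$ we have $B_jB_j^*=\Id$. For almost every $x$ we have $QS(x)=-Qx$ and
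$B_jS(x)=s_j(B_jx)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:equality}]
By \eqref{eq:cond} and the conditional Jensen inequality,
$|v|^2=\E\ip{v}{S}^2\ge\E\ip{B_jv}{s_j}^2=|B_jv|^2$. So $\tr B_jB_j^*\le n_j$, with equality
only if $B_jB_j^*=\Id$. By \eqref{eq:cond} again,
\[
 \E|Q^{1/2}(S+X)|^2=\E\ip{QX}{X}-\tr Q ;
\]
the nonnegativity of this quantity is the Cram\'er--Rao inequality. Subtracting the trace
of \eqref{eq:frame} from \eqref{eq:poho}, we find that
\[
 0=\E|Q^{1/2}(S+X)|^2+\sum_jc_j\big(n_j-\tr B_jB_j^*\big).
\]
Every term is nonnegative, so every term vanishes. Now \eqref{eq:cond} also gives
$\E|B_jS-s_j|^2=n_j-2n_j+n_j=0$. As $\mu$ is positive, these almost sure identities hold
Lebesgue almost everywhere.
\end{proof}

\subsection{Solving the functional equation}

We do not yet know that $\mu$ is locally bounded below, so we cannot differentiate $S$.
Instead we use finite differences, which make sense for any measurable function.

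\begin{lemma}\label{lem:poly}
The map $S$ agrees almost everywhere with a polynomial map.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:poly}]
Let $Y(x)=S(x)+x$ and $\Delta_zY(x)=Y(x+z)-Y(x)$. By Lemma \ref{lem:equality}, $QY=0$ and
$B_jY$ is a function of $B_jx$. We claim that for all $T\subseteq[m]$, all
$z_j\in\ker B_j$, and all $w\in\R^n$,
\begin{equation}\label{eq:diff}
 \Delta_w^{m-|T|}\Big(\prod_{j\in T}\Delta_{z_j}\Big)Y=0\quad\text{a.e.}
\end{equation}
We use downward induction on $|T|$. Put $I=[m]\setminus T$, and note that
$(\prod_T\Delta_{z_j})Y$ takes values in $E_I$. By \eqref{eq:frame}, every $v\in E_I$
satisfies $|v|^2\le c(I)|v|^2$. So if $c(I)<1$, then $E_I=0$ and \eqref{eq:diff} holds.
This covers $T=[m]$. If $c(I)\ge1$, then by \eqref{eq:reduced} we can write
$w=\sum_{j\in I}z_j'$ with $z_j'\in\ker B_j$. Then $\Delta_w$ is a sum of translates of the
operators $\Delta_{z_j'}$, and \eqref{eq:diff} follows from its versions for the sets
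$T\cup\{j\}$.

Taking $T=\varnothing$ gives Fr\'echet's equation $\Delta_w^mY=0$, and we finish with the
classical argument. For a.e.\ $x$ the equation holds for a.e.\ $w$, and it expresses $Y(x)$
as a signed binomial sum of $Y(x+kw)$, $1\le k\le m$. Given $R$, choose $M$ so that the
measure of $\{|x|\le R+m:|Y(x)|>M\}$ is less than $1/m$ times that of the unit ball. For
$|x|\le R$, the set of $|w|\le1$ such that $|Y(x+kw)|\le M$ for all $1\le k\le m$ then has
positive measure. Thus $|Y|\le2^mM$ a.e.\ on $\{|x|\le R\}$. So $Y$ is a distribution, and
letting $t\to0$ in $t^{-m}\Delta_{tw}^mY=0$ gives $\partial_w^mY=0$ for every $w$. By
polarization, all derivatives of $Y$ of order $m$ vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Since $\nabla\mu=\mu S$ with $S$ polynomial, $\mu$ is smooth. It solves a linear ordinary
differential equation along every line, so it never vanishes. Let $W=\log\mu$, let
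$P_j=B_j^*B_j$, which is an orthogonal projection, and let $P_0$ be the orthogonal
projection onto $\ker Q$. Fix $x$ and consider the cubic form
$\tau(\xi)=D^3W(x)(\xi,\xi,\xi)$. Differentiating the identities of Lemma
\ref{lem:equality} gives $D^3W(P_ju,(\Id-P_j)v,\cdot)=0$ and $D^3W(Qu,\cdot,\cdot)=0$. Hence
\[
 \tau(\xi)=\tau(P_j\xi)+\tau(\xi-P_j\xi),\qquad\tau(\xi)=\tau(P_0\xi).
\]
Suppose that $\tau\not\equiv0$, and let $\xi$ maximize $\tau$ on the unit sphere. The
maximum is positive, so $1\le|P_j\xi|^3+|\xi-P_j\xi|^3$ and $1\le|P_0\xi|^3$. Thus
$P_j\xi\in\{0,\xi\}$ for every $j$, and $Q\xi=0$. For $I=\{j:P_j\xi=\xi\}$ we have
$\xi\in E_I$, and \eqref{eq:frame} gives $c(I)=1$. This contradicts the assumption that
the datum is reduced.

So $W$ is quadratic and $\mu$ is Gaussian, as are its marginals $f_j$. Since $J=\Id$, the
covariance of $\mu$ is the identity. Its mean $a$ satisfies $Qa=0$, by Lemma
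\ref{lem:equality}. Evaluating \eqref{eq:mu} at $a$ and taking the trace in
\eqref{eq:frame}, we get
\[
 \lambda=(2\pi)^{(n-\sum_jc_jn_j)/2}=(2\pi)^{\tr Q/2}.
\]

It remains to bound $\BL$ by this number. The geometric Brascamp--Lieb inequality of Ball
and Barthe (see \cite{Ba} or \cite[Proposition 2.8]{BCCT}) states that if $d_i>0$,
$L_iL_i^*=\Id$ and $\sum_id_iL_i^*L_i=\Id$, then
$\int\prod_ig_i(L_ix)^{d_i}dx\le\prod_i(\int g_i)^{d_i}$ for all $g_i\ge0$. Write
$Q=\sum_iq_iu_iu_i^*$ with $q_i>0$ and unit vectors $u_i$, so that
$e^{-q(x)}=\prod_i(e^{-\ip{u_i}{x}^2/2})^{q_i}$. By \eqref{eq:frame} and Lemma
\ref{lem:equality}, the inequality applies to the maps $B_j$ together with the maps
$u_i^*$. It gives $\BL\le(2\pi)^{\tr Q/2}$.
\end{proof}

\section{Analysis of particular inequalities}\label{sec:examples}

\subsection{Transversal data}

\begin{lemma}\label{lem:positive}
Under the hypotheses of Theorem \ref{thm:nonneg}, every $F_j$ is positive almost everywhere.
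\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:positive}]
For $k\ne j$ the map $B_k$ sends $\ker B_j$ onto $\R^{n_k}$. So the set
\[
 \Omega_j=\Big\{y:\int_{\{B_jx=y\}}\prod_{k\ne j}\one_{\{F_k>0\}}(B_kx)\,d\sigma(x)>0\Big\}
\]
does not depend on the choice of representatives $F_k$. It is open, because the integral
over a bounded part of the fiber depends continuously on $y$, by continuity of translation
in $L^1_{\mathrm{loc}}$. By \eqref{eq:EL}, $\Omega_j=\{F_j>0\}$ up to a null set. We may
therefore replace $\{F_k>0\}$ by the open set $\Omega_k$ in the definition of $\Omega_j$.
It follows that for every $x$,
\begin{equation}\label{eq:closure}
 B_kx\in\Omega_k\text{ for all }k\ne j\quad\Longrightarrow\quad B_jx\in\Omega_j .
\end{equation}
The set $\Omega=\bigcap_jB_j^{-1}\Omega_j$ is open, and it is nonempty because $\Omega_1$ is.
Suppose that $\Omega\ne\R^n$. Pick $x_1\in\Omega$, and let $x_0$ be a nearest point of the
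complement. By \eqref{eq:closure}, there are two indices $j\neq k$ with
$B_jx_0\notin\Omega_j$ and $B_kx_0\notin\Omega_k$. The affine spaces $x_0+\ker B_j$ and
$x_0+\ker B_k$ are disjoint from $\Omega$, so $x_0$ is the nearest point to $x_1$ on each of
them. Hence $x_1-x_0$ is orthogonal to $\ker B_j+\ker B_k=\R^n$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonneg}]
Let $f_j=F_j^{p_j}/\|F_j\|_{p_j}^{p_j}$. Multiplying \eqref{eq:EL} by $F_j(y)$ shows that
the density of $B_jX$ is proportional to $f_j$, and hence equal to it. By Lemma
\ref{lem:positive}, $\ff$ is a positive critical point. Since all $c_j<1$, a set $I$ with
$c(I)=1$ has at least two elements, so $N_I=\R^n$. Both conclusions of Theorem
\ref{thm:general} apply.
\end{proof}

\subsection{Young's inequality}

\begin{proof}[Proof of Theorem \ref{thm:young}]
Take $Q=0$, $c_j=1/p_j$, and the maps $x$, $y$, $-x-y$ on $\R^d\times\R^d$. Their kernels
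are pairwise complementary, and \eqref{eq:EL} is \eqref{eq:youngEL}. By Theorem
\ref{thm:nonneg} the triple is a maximizer, and
$F_j(x)=\alpha_j\exp(-\ip{C_j^{-1}(x-a_j)}{x-a_j})$ for some positive definite $C_j$.
Substituting in \eqref{eq:youngEL} gives $a_j=-a_k-a_l$ and $C_j/(p_j-1)=C_k+C_l$. Thus
$p_j'C_j=C_1+C_2+C_3$ for each $j$, and we take $A=(C_1+C_2+C_3)^{-1}$.
\end{proof}

\subsection{The Strichartz inequality}

Let $d\in\{1,2\}$ and $k=1+2/d$. The diagonal $\{(w,\dots,w)\}$ has codimension two in
$(\R^d)^k$. Let $\mathcal G$ be the circle of rotations which fix it pointwise, with Haar
probability measure $dR$. We use three known results.
\begin{enumerate}
\item For real $f$ and $F=f^{\otimes k}$, Hundertmark and Zharnitsky \cite{HZ} proved that
$\|e^{it\Delta}f\|_{L^{2k}}^{2k}=C_d\int_{\mathcal G}\int F(x)F(Rx)\,dx\,dR$.
\item Every maximizer has the form $e^{A|x|^2+\ip{B}{x}+C}$, with $A,C\in\mathbb C$,
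$B\in\mathbb C^d$ and $\operatorname{Re}A<0$ \cite{F,HZ}.
\item Every critical point satisfies $e^{\eps|\xi|^2}\hat f\in L^2$ for some $\eps>0$. This
is \cite[Theorem 1.1]{JS} for $d=2$ and \cite[Theorem 1.1]{FS} for $d=1$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:strichartz}]
Normalize $\|f\|_2=1$. By the third result, $f$ belongs to $H^1$ and is real analytic, so it
is positive almost everywhere. Let $\lambda=\iint F(x)F(Rx)\,dx\,dR$, and let $\E$ denote
expectation under $\lambda^{-1}F(x)F(Rx)\,dx\,dR$. This measure is invariant under
$(x,R)\mapsto(Rx,R^{-1})$, and the law of $x=(x_1,\dots,x_k)$ is invariant under
permutations. By the first result, criticality says that each $x_i$ has density $f^2$.

Put $s=\nabla f/f$, $S=\nabla F/F=(s(x_1),\dots,s(x_k))$ and
$S_R=\nabla(F\circ R)/(F\circ R)$. Then $\E|S_R|^2=\E|S|^2=k\|\nabla f\|_2^2<\infty$. For a
smooth compactly supported vector field $\psi$ on $\R^d$, two integrations by parts give
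\[
 \E\ip{(S+S_R)_i}{\psi(x_i)}=-\E\operatorname{div}\psi(x_i)=2\,\E\ip{s(x_i)}{\psi(x_i)}.
\]
By density we may take $\psi=s$. Summing over $i$ gives $\E\ip{S_R}{S}=\E|S|^2$, and so
$\E|S-S_R|^2=0$. Thus for a.e.\ $R$ the ratio $(F\circ R)/F$ is constant on a ball where
$F>0$. By analyticity $F\circ R$ is a multiple of $F$. Both are nonnegative with norm one, so
they are equal. Hence $\lambda=1$, which is the largest possible value by the
Cauchy--Schwarz inequality. So $f$ is a maximizer, and the second result together with
$f\ge0$ gives the stated form.
\end{proof}

\end{document}
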